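\documentclass[reqno]{amsproc}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{thma}{Theorem A}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\E{\mathbb{E}}
\newcommand\wh{\widehat}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cM{\mathcal{M}}
\newcommand\cT{\mathcal{T}}
\newcommand\dist{\operatorname{dist}}
\newcommand\sgn{\operatorname{sgn}}

\begin{document}

\title[Moduli of smoothness and Fourier sums]
{Moduli of smoothness and growth properties of Fourier sums: Hardy's logarithm is not sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42A20, 26A15, 94A17}
\keywords{Fourier sums, moduli of smoothness, almost everywhere convergence, entropy}

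\begin{abstract}
Hardy proved in 1913 that the Fourier sums of an integrable function are
$o(\log n)$ almost everywhere. We show that this is not best possible: they are
$o(\log n/(\log\log n)^{\gamma})$ almost everywhere for every $\gamma<1/60$. In
the other direction, no bound of order $o(\sqrt{\log n})$ is valid, which removes
a factor $\sqrt{\log\log n}$ from Konyagin's almost everywhere estimate. As
applications we obtain a condition on the $L^1$ modulus of smoothness, weaker
than Dini's, for almost everywhere convergence, and a smoother example of
divergence.
\end{abstract}
\maketitle

\section{Introduction}

Our subject is the link between the integral smoothness of a function and the
size of its Fourier sums. Let $\T=\R/2\pi\Z$, let $S_nf$ be the $n$-th partial
sum of the Fourier series of $f\in L^1(\T)$, and put
\[
\omega_l(f,t)_p=\sup_{|h|\le t}\|\Delta_h^lf\|_p,\qquad
\Delta_hf(x)=f(x+h)-f(x),\quad l\in\N.
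\]
For a single coefficient the link is the Lebesgue estimate
$|\wh f_n|\lesssim\omega_l(f,1/|n|)_1$. Gorbachev and Tikhonov \cite{GT} developed
it into two-sided weighted inequalities for $1<p<\infty$. In that range $S_nf$
converges almost everywhere (a.e.) without any smoothness, by the Carleson--Hunt
theorem. At the endpoint $p=1$ Kolmogorov's example shows that the sums may
diverge a.e., and two questions arise. How fast can they grow, and how much
smoothness makes them converge? The known answers are as follows.

\begin{thma}
\textup{(i) (Hardy \cite{Ha})} If $f\in L^1(\T)$, then $S_nf(x)=o(\log n)$ a.e.

\textup{(ii) (Dini's test and Fubini's theorem)} If
$\int_0^1\omega_1(f,t)_1\,dt/t<\infty$, then $S_nf\to f$ a.e.

\textup{(iii) (Konyagin \cite{Ko1})} If $\psi>0$ is nondecreasing and
$\psi(n)=o\bigl(\sqrt{\log n/\log\log n}\,\bigr)$, then there is $f\in L^1(\T)$
with $\limsup_n|S_nf(x)|/\psi(n)=\infty$ everywhere.
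\end{thma}

Whether (i) is best possible is an old question going back to Hardy; see
\cite[Ch.~VIII]{Zy} and the survey \cite{Ko2}. For the Walsh system Bochkarev
\cite{Bo} proved (iii) with $\psi(n)=o(\sqrt{\log n})$.

We have two aims. First, we answer the question about (i) in the negative, and we
reach Bochkarev's rate for the trigonometric system.

\begin{theorem}\label{t1}
\textup{(A)} Let $0<\gamma<1/60$. For every $f\in L^1(\T)$,
\[
S_nf(x)=o\Bigl(\frac{\log n}{(\log\log n)^{\gamma}}\Bigr)\quad\text{a.e.}
\]

\textup{(B)} If $\psi>0$ is nondecreasing and $\psi(n)=o(\sqrt{\log n})$, then
there is $f\in L^1(\T)$ with $\limsup_n|S_nf(x)|/\psi(n)=\infty$ a.e.
\end{theorem}

Second, we obtain the corresponding conditions on the modulus of smoothness.

\begin{theorem}\label{t2}
\textup{(A)} Let $0<\gamma<1/60$, $l\in\N$, and $f\in L^1(\T)$. If
\begin{equation}\label{dini}
\int_0^{1/4}\frac{\omega_l(f,t)_1}{(\log\log(1/t))^{\gamma}}\,\frac{dt}{t}<\infty,
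\end{equation}
then $S_nf\to f$ a.e.

\textup{(B)} There is $f\in L^1(\T)$ with
$\omega_1(f,t)_1=O\bigl((\log(1/t))^{-1/2}\bigr)$ whose Fourier series diverges a.e.
\end{theorem}

We know of no earlier improvement of Hardy's bound that holds for all
$f\in L^1(\T)$. The exponent $1/60$ has not been optimized.

Both parts (A) come from an inequality for Fourier transforms on finite groups,
proved in Section~2. Section~3 transfers it to Fourier sums. Section~4 contains
the example behind parts (B). In Section~5 we deduce Theorems \ref{t1} and
\ref{t2} and discuss what remains open.

Several ideas are borrowed. Section~2 uses the entropy calculus of sums
\cite{Ta}, and it minimizes an entropy functional in the spirit of \cite{GGMT}.
Lemma~\ref{l-spec} is related to approximate duality \cite{BR}, and its proof
contains the entropy argument for finite de~Finetti theorems \cite{BGK}.
Lemma~\ref{l-var} uses the local transition argument of \cite{KNTZ} and the
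duality of channels \cite{Re}. The choice of a gap in a spectrum is the device of
the spectral regularity lemma \cite{Sz}. Averaging over dyadic grids is due to
Petermichl \cite{Pe}. The example in Section~4 belongs to the line of
\cite{Ko1,Bo} and uses a hashing representation of the comparison matrix, as
in~\cite{AW}.

Logarithms are natural. The constants $c,C>0$ and those in $\lesssim$ are
absolute, except that in Section~5 they may depend on $l$ and $\gamma$. We write
\[
\varphi(N)=N(\log N)^{-1/60}.
\]

\section{Growth of Fourier transforms along a filtration. The case of finite groups}

Let $G$ be a finite abelian group and $\wh G$ its group of characters. In this
section a measure is always a probability measure, and
$\wh\mu(u)=\sum_vu(v)\mu(v)$.

\begin{theorem}\label{t3}
Let $N\ge2$ be an integer and $\log|G|\le N$. Let $b_1,\dots,b_N$ be independent
uniform bits and $\cF_j=\sigma(b_1,\dots,b_j)$. Let $V$ be a $G$-valued random
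variable on the same probability space, and $\mu_j$ its conditional law given
$\cF_j$. Then
\begin{equation}\label{main}
\E\max_{u\in\wh G}\sum_{j=1}^N|\wh\mu_j(u)-\wh\mu_{j-1}(u)|\lesssim\varphi(N).
\end{equation}
\end{theorem}

\begin{remark*}
The trivial bound is $2N$, and it corresponds to the Lebesgue constant. For a
fixed $u$ the expected sum is at most $\sqrt N$. The difficulty is that $u$ may
depend on all the bits.
\end{remark*}

The plan is to cut $G$ into cells on which the characters with a large Fourier
coefficient lie near a space of controlled dimension (Lemma~\ref{l-spec}). A gap
in a spectrum lowers this dimension further, and low dimension forces small
variation (Lemma~\ref{l-var}).

We may assume that $N$ is large. Put $\delta=(\log N)^{-1/60}$, and let
$\Lambda\in[N^{0.95},N^{0.99}]$ be a parameter, to be chosen at the end.

\subsection{Three concave functionals}
We write $H$, $I$, $D$ for entropy, mutual information and relative entropy
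\cite{CT}. If $d_{TV}$ is the total variation distance, then $2d_{TV}^2\le D$
(Pinsker's inequality), and $|H(\mu)-H(\mu')|\le Nd_{TV}(\mu,\mu')+1$ for measures
on $G$. Also
\begin{equation}\label{sub}
I(V;X,Y)\le I(V;X)+I(V;Y)\quad\text{if $X,Y$ are independent given $V$.}
\end{equation}

For density matrices, $H$ and $D$ denote the von Neumann entropy and relative
entropy \cite[Chs.~3,~5]{Wa}. The entropy $H$ is concave and subadditive. It does
not decrease when the off-diagonal blocks of a matrix are deleted. For a random
density matrix $\tau$,
\[
H(\E\tau)-\E H(\tau)=\E D(\tau\|\E\tau),
\]
and this is at most the Shannon entropy of the law of $\tau$. Uhlmann's theorem
and the bound $\|\sqrt\tau\sqrt{\tau'}\|_1\ge e^{-D(\tau\|\tau')/2}$ give the
following fact.

\smallskip\noindent\textbf{(U)} If unit vectors
$\xi,\xi'\in\mathcal K\otimes\mathcal K'$ have partial traces $\tau,\tau'$ on
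$\mathcal K$, then $\|\xi-Q\xi'\|^2\le D(\tau\|\tau')$ for some unitary $Q$ acting
on $\mathcal K'$.

\smallskip
For measures $\mu,\alpha$ on $G$ let $\alpha_v$ be the shift of $\alpha$ by $v$,
and put
\begin{equation}\label{Imu}
I_\mu(\alpha)=H(\mu*\alpha)-H(\alpha)=\min_\pi\sum_v\mu(v)D(\alpha_v\|\pi).
\end{equation}
The minimum is attained at $\pi=\mu*\alpha$. This quantity equals $I(V;V+T)$ for
independent $V\sim\mu$, $T\sim\alpha$, and it is concave in $\mu$. The first
functional is
\[
\Phi_1(\mu)=\min_\alpha\{H(\alpha)+N^{0.2}I_\mu(\alpha)\}.
\]

On $\ell^2(G)$ let $X_v$ be the shift by $v$ and $M_u$ the multiplication by $u$,
so that $M_uX_v=u(v)X_vM_u$. A \emph{probe} is a unit vector
$\Psi\in\ell^2(G)\otimes\mathcal A\otimes\mathcal B$, where $\mathcal A,\mathcal B$
are any finite-dimensional Hilbert spaces. Let $\sigma$ be its partial trace on
$\ell^2(G)\otimes\mathcal A$ and $\rho$ its partial trace on
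$\ell^2(G)\otimes\mathcal B$. For measures $\mu$ on $G$ and $\nu$ on $\wh G$ put
\begin{align*}
\sigma(\mu)&=\sum_v\mu(v)X_v\sigma X_v^*,&
\mathcal I_\mu(\Psi)&=H(\sigma(\mu))-H(\sigma)\ge0,\\
\rho(\nu)&=\sum_u\nu(u)M_u\rho M_u^*,&
\mathcal J_\nu(\Psi)&=H(\rho(\nu))-H(\rho)\ge0.
\end{align*}
We write $\mathcal J_*$ when $\nu$ is uniform. The second functional is
\[
\Phi_2(\mu)=\inf_\Psi\{\mathcal J_*(\Psi)+\delta^{-4}\mathcal I_\mu(\Psi)\}.
\]
Both $\Phi_1$ and $\Phi_2$ are concave. They take values in $[0,N]$, as the
uniform measure $\alpha$ and a constant vector $\Psi\in\ell^2(G)$ show.

For a partition $Z$ of $G$, regarded as a random variable under $\mu$, let
$\mu^z$ be $\mu$ conditioned on the cell $z$. The third functional is
\[
\Phi(\mu)=\min_Z\Bigl\{\Lambda H(Z)+\sum_z\mu(z)\bigl(\Phi_1(\mu^z)+\Phi_2(\mu^z)\bigr)\Bigr\}.
\]
It is concave and takes values in $[0,2N]$. Refining each cell optimally gives
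\begin{equation}\label{refine}
\Phi(\mu)\le\Lambda H(Z)+\sum_z\mu(z)\Phi(\mu^z)\quad\text{for every }Z.
\end{equation}
The \emph{excess} of a pair $(\mu,\alpha)$ is
\[
\varepsilon(\mu,\alpha)=H(\alpha)+N^{0.2}I_\mu(\alpha)+\Phi_2(\mu)-\Phi(\mu)\ge0.
\]

\subsection{Characters with a large Fourier coefficient}

\begin{lemma}\label{l-flat}
Let $T\sim\alpha$ and $W\sim\beta$ be independent, and let $A\subset G$ with
$\mu(A)=r>0$. Then
\[
H(T-W)-H(W)\le\frac{\varepsilon(\mu,\alpha)}{r}+\Lambda\log\frac er+N^{0.2}I_{\mu^A}(\beta).
\]
\end{lemma}

\begin{proof}
Denote the left-hand side by $g$, and let $V\sim\mu^A$ be independent of $(T,W)$.
We have $H(T\mid T-W)=H(\alpha)-g$. By \eqref{sub},
\[
I(V;V+T\mid T-W)=I(V;V+T,V+W)\le I_{\mu^A}(\alpha)+I_{\mu^A}(\beta).
\]
Using the conditional laws of $T$ given $T-W$ in the definition of $\Phi_1$, we get
\[
\Phi_1(\mu^A)\le H(\alpha)-g+N^{0.2}\bigl(I_{\mu^A}(\alpha)+I_{\mu^A}(\beta)\bigr).
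\]
Now test $\Phi(\mu)$ with the partition $\{A,G\setminus A\}$, whose entropy is at
most $r\log(e/r)$, and use $\alpha$ on $G\setminus A$. By the concavity of
$I_\mu(\alpha)$ and $\Phi_2(\mu)$,
\[
0\le\varepsilon(\mu,\alpha)+\Lambda r\log(e/r)-rg+rN^{0.2}I_{\mu^A}(\beta).\qedhere
\]
\end{proof}

\begin{lemma}\label{l-spec}
Let $\mu,\theta,\alpha$ be measures on $G$ with
$\varepsilon(\mu,\alpha)\le\delta^{49}\Lambda$ and $I_\theta(\alpha)\le N^{0.8}$.
Then there is a subspace $E\subset L^2(\theta)$ with $\dim E\le e^{\Lambda/\delta}$
such that
\[
\dist^2(u,E)\le4N^{-0.15}\quad\text{whenever }|\wh\mu(u)|\ge\delta.
\]
\end{lemma}

\begin{proof}
Put $n=\lceil N^{0.3}\rceil$, $m=2n^3$, $\kappa=3\log(1/\delta)$, and
$K=\Lambda/(2\delta)$. By \eqref{Imu}, the set
$A_0=\{v\colon D(\alpha_v\|\theta*\alpha)\le\Lambda\}$ satisfies
$\theta(G\setminus A_0)\le N^{-0.15}$.

Under a law $P$, let $V_0\sim\theta$ and $V_1,\dots,V_m\sim\mu$ be independent.
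Let $W=V_1+\dots+V_m$ and $Y=V_0-W$ have laws $\beta$ and $\pi$. We claim that
\begin{equation}\label{claim}
P(\mathcal E)\le\delta^{3m},\qquad\text{where }
\mathcal E=\{V_0\in A_0,\ \beta(W)>e^K\pi(Y)\}.
\end{equation}
Suppose that $P(\mathcal E)>\delta^{3m}=e^{-\kappa m}$.

\emph{Step 1: a nearly independent block.} We work under $Q=P(\cdot\mid\mathcal E)$,
for which $V_1,\dots,V_m$ are exchangeable. Put
\[
a_i=\E D\bigl(\operatorname{Law}(V_{i+1}\mid V_1,\dots,V_i)\,\big\|\,\mu\bigr),\qquad0\le i<m.
\]
By the chain rule and exchangeability, $\sum_ia_i\le\kappa m$ and
\[
a_{i+k}-a_i=I(V_{i+k+1};V_{i+1},\dots,V_{i+k}\mid V_1,\dots,V_i)\ge0.
\]
Hence $a_{n^3}\le2\kappa$, and there is $i\le n^3-n$ with
$a_{i+n}-a_i\le2\kappa/n^2$. Let $F=(V_1,\dots,V_i)$ and
$W_k=V_{i+1}+\dots+V_{i+k}$. Since $H(W_n\mid F)\le N$, there is $0\le k<n$ with
$H(W_{k+1}\mid F)-H(W_k\mid F)\le N/n$.

Let $\mu_F$ and $\beta_F$ be the conditional laws of $V_{i+k+1}$ and $W_k$ given
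$F$. By Pinsker's inequality, the conditional law of $W_{k+1}$ is at mean distance
at most $\sqrt\kappa/n$ from $\mu_F*\beta_F$. Therefore
\[
\E I_{\mu_F}(\beta_F)\le\frac Nn+\frac{\sqrt\kappa N}{n}+1\le\frac{3\sqrt\kappa N}{n},
\qquad\E D(\mu_F\|\mu)=a_i\le2\kappa.
\]
Call a value $f$ of $F$ \emph{good} if $I_{\mu_f}(\beta_f)\le12\sqrt\kappa N/n$ and
$D(\mu_f\|\mu)\le8\kappa$. Then $Q(F\text{ is good})\ge1/2$.

For a good $f$ put
$A=\{v\colon D((\beta_f)_v\|\mu_f*\beta_f)\le24\sqrt\kappa N/n\}$. Then
$\mu_f(A)\ge1/2$ and $I_{\mu^A}(\beta_f)\le24\sqrt\kappa N/n$. Moreover,
\[
8\kappa\ge D(\mu_f\|\mu)\ge\tfrac12\log\frac1{\mu(A)}-\log2,
\]
so $\mu(A)\ge\delta^{48}/4\ge\delta^{49}$. Let $T\sim\alpha$ be independent of all
the $V_j$. Lemma~\ref{l-flat} gives, for every good $f$,
\begin{equation}\label{absorb}
H(T-W_k\mid F=f)-H(W_k\mid F=f)\le C\Lambda\log(1/\delta).
\end{equation}

\emph{Step 2: a contradiction.} We now work under
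$Q'=Q(\cdot\mid F\text{ is good})$. The conditional laws given $F$ do not change,
and $D(Q'\|P)\le\kappa m+1\le\Lambda$. Since $P$ is a product, the mutual
information between two disjoint groups of the $V_j$, given a third group, is at
most $\Lambda$. The law $Q'$ is carried by $\mathcal E$, so
\[
K\le\E\log\frac{\beta(W)}{\pi(Y)}\le H(Y)-H(W)+\Lambda\le I(V_0;Y)+\Lambda.
\]
The variable $Y$ is a function of $F$, $V_0-W_k$, and $R=(V_{i+k+1},\dots,V_m)$.
Thus
\begin{align*}
I(V_0;Y)&\le I(V_0;F)+I(V_0;V_0-W_k\mid F)+I(V_0,W_k;R\mid F)\\
&\le3\Lambda+H(V_0-W_k\mid F)-H(W_k\mid F).
\end{align*}
Adding the independent variable $T$ and using \eqref{sub}, we get
\begin{align*}
H(V_0-W_k\mid F)&\le H(V_0+T-W_k\mid F)\\
&\le I(V_0;V_0+T\mid F)+I(V_0;W_k\mid F)+H(T-W_k\mid F).
\end{align*}
The first term on the right is at most $\Lambda$ by \eqref{Imu}, because
$V_0\in A_0$. The second is also at most $\Lambda$. With \eqref{absorb} this gives
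$K\le6\Lambda+C\Lambda\log(1/\delta)$, which is false for large $N$. So
\eqref{claim} holds.

\emph{Step 3: the subspace.} Put $h(v,y)=\beta(v-y)$ if $v\in A_0$ and
$\beta(v-y)\le e^K\pi(y)$, and $h(v,y)=0$ otherwise. The operator
$\mathcal Hg(v)=\sum_yh(v,y)g(y)$ from $L^2(\pi)$ to $L^2(\theta)$ has squared
Hilbert--Schmidt norm at most $e^K$. Let $E$ be spanned by its left singular
vectors with singular values at least $\delta^{2m}$. Then
$\dim E\le e^K\delta^{-4m}\le e^{\Lambda/\delta}$, and
$\dist(\mathcal Hu,E)\le\delta^{2m}$ for every character $u$. Since
$\sum_y\beta(v-y)u(y)=u(v)\overline{\wh\mu(u)}{}^{\,m}$, \eqref{claim} yields
\[
\bigl\|\overline{\wh\mu(u)}{}^{\,m}u\chi_{A_0}-\mathcal Hu\bigr\|_{L^2(\theta)}^2
\le P(\mathcal E)\le\delta^{3m}.
\]
If $|\wh\mu(u)|\ge\delta$, we obtain
$\dist(u,E)\le N^{-0.075}+\delta^{m/2}+\delta^m\le2N^{-0.075}$.
\end{proof}

\subsection{Small entropy implies small variation}
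For measures $\mu$ on $G$ and $\nu$ on $\wh G$ define a positive operator of trace
one on $L^2(\mu)$ by
\[
\cT(\mu,\nu)g=\sum_u\nu(u)\langle g,u\rangle u.
\]

\begin{lemma}\label{l-var}
Let $\cG_0\subset\dots\subset\cG_\ell$ be finite $\sigma$-algebras, with $\cG_0$
trivial. Let $V$ and $U$ be random elements of $G$ and $\wh G$, with conditional
laws $\mu_j$ and $\nu_j$ given $\cG_j$. If $L$ divides $\ell$, then
\[
\frac1\ell\sum_{j=1}^\ell\E|\wh\mu_j(U)-\wh\mu_{j-1}(U)|\le\frac1{\sqrt L}+3\sqrt{\frac{LB}{\ell}},
\]
where
$B=2+\delta^{-4}H(\cT(\mu_0,\nu_0))+\delta^4\bigl(\Phi_2(\mu_0)-\E\Phi_2(\mu_\ell)\bigr)$.
\end{lemma}

\begin{proof}
Fix a probe $\Psi$ that attains $\Phi_2(\mu_0)$ up to $1$. Using it also for
$\mu_\ell$ gives
\begin{equation}\label{bob}
H(\sigma(\mu_0))-\E H(\sigma(\mu_\ell))\le\delta^4\bigl(\Phi_2(\mu_0)-\E\Phi_2(\mu_\ell)+1\bigr).
\end{equation}
Consider the probe $\Psi'=\sum_u\sqrt{\nu_0(u)}\,M_u\Psi\otimes e_u$, where the new
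factor $\ell^2(\wh G)$ is joined to $\mathcal A$. Its matrix $\rho'$ equals
$\rho(\nu_0)$, so $\mathcal J_*(\Psi')=\mathcal J_*(\Psi)-\mathcal J_{\nu_0}(\Psi)$.
Further,
\[
X_v\Psi'=\mathbf M(X_v\Psi\otimes\phi_v),\qquad
\mathbf M=\sum_uM_u\otimes e_ue_u^*,\qquad
\phi_v=\sum_u\sqrt{\nu_0(u)}\,\overline{u(v)}\,e_u.
\]
The unitary $\mathbf M$ does not act on $\mathcal B$. The matrix
$\sum_v\mu_0(v)\phi_v\phi_v^*$ has the same nonzero eigenvalues as
$\cT(\mu_0,\nu_0)$. By subadditivity,
$\mathcal I_{\mu_0}(\Psi')\le\mathcal I_{\mu_0}(\Psi)+H(\cT(\mu_0,\nu_0))$. The choice
of $\Psi$ now implies
\begin{equation}\label{alice}
H(\rho(\nu_0))-\E H(\rho(\nu_\ell))\le\mathcal J_{\nu_0}(\Psi)\le\delta^{-4}H(\cT(\mu_0,\nu_0))+1.
\end{equation}

Split the indices into blocks $i<j\le i+L$. Let $\iota_i\ge0$ be the decrease of
$\E H(\sigma(\mu_j))+\E H(\rho(\nu_j))$ from $j=i$ to $j=i+L$. By \eqref{bob} and
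\eqref{alice}, $\sum_i\iota_i\le B$.

Fix a block and an atom of $\cG_i$. For the atoms $c$ of $\cG_{i+L}$ inside it, let
$\mu[c]$ and $\nu[c]$ be the conditional laws, and put
\[
s_c^2=D\bigl(\sigma(\mu[c])\,\|\,\sigma(\mu_i)\bigr),\qquad
t_c^2=D\bigl(\rho(\nu[c])\,\|\,\rho(\nu_i)\bigr).
\]
The full expectation of $s_c^2+t_c^2$ is $\iota_i$.

Adjoin two factors $\ell^2(\wh G)$ and $\ell^2(G)$ to the space of $\Psi$. Let
$\mathbf M$ be as above, let $\mathbf X=\sum_vX_v\otimes e_ve_v^*$, and put
$\xi(\nu,\mu)=\Psi\otimes\sqrt\nu\otimes\sqrt\mu$. A function $w$ on $\wh G$ with
$|w|\le1$ acts on the factor $\ell^2(\wh G)$ by multiplication. The commutation
rule gives
\[
\sum_u\nu(u)w(u)\wh\mu(u)=\langle w\mathbf M\mathbf X\xi(\nu,\mu),\,\mathbf X\mathbf M\xi(\nu,\mu)\rangle.
\]
The vector $\mathbf X(\Psi\otimes\sqrt\mu)$ has partial trace $\sigma(\mu)$, and
$\mathbf M(\Psi\otimes\sqrt\nu)$ has partial trace $\rho(\nu)$. By (U) there are
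unitaries $Q_c$ on $\mathcal B\otimes\ell^2(G)$ and $P_c$ on
$\mathcal A\otimes\ell^2(\wh G)$, both involving the adjoined factors, such that for
all $\mu,\nu$
\[
\|\mathbf X\xi(\nu,\mu[c])-Q_c\mathbf X\xi(\nu,\mu_i)\|\le s_c,\qquad
\|\mathbf M\xi(\nu[c],\mu)-P_c\mathbf M\xi(\nu_i,\mu)\|\le t_c.
\]
Now $Q_{c'}$ commutes with $w$, $\mathbf M$ and $P_c$, while $P_c$ commutes with
$\mathbf X$. Hence, for any two atoms $c,c'$,
\begin{equation}\label{factor}
\Bigl|\sum_u\nu[c](u)\,w(u)\,\wh{\mu[c']}(u)-\langle p_{c,w},q_{c'}\rangle\Bigr|\le t_c+s_{c'},
\end{equation}
where the vectors
\[
p_{c,w}=P_c^*w\mathbf M\mathbf X\xi(\nu[c],\mu_i),\qquad
q_{c'}=Q_{c'}^*\mathbf X\mathbf M\xi(\nu_i,\mu[c'])
\]
have norm at most $1$.

Put $\bar q_j=\E(q_c\mid\cG_j)$. Average \eqref{factor} over $c'$ in the atom of
$\cG_j$ containing $c$, do the same for $\cG_{j-1}$, and subtract. Choose $w$,
depending on $c$ and $j$, with $w(\wh\mu_j-\wh\mu_{j-1})=|\wh\mu_j-\wh\mu_{j-1}|$.
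Taking expectations, we obtain
\[
\E|\wh\mu_j(U)-\wh\mu_{j-1}(U)|\le\E\|\bar q_j-\bar q_{j-1}\|+2\E(s_c+t_c).
\]
Since $\bar q_j$ is a martingale in the unit ball of a Hilbert space, the sum over
the block is at most $\sqrt L+2L\sqrt{2\iota_i}$. It remains to add the $\ell/L$
blocks and apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The estimate on one window}
Put $L=\lceil\delta^{-2}\rceil$, and fix a multiple $\ell$ of $L$ with
$\delta^{50}\Lambda\le\ell\le2\delta^{50}\Lambda$. Let $\eta_\Lambda(\mu,\nu)$ be the
sum of the eigenvalues $e^{-x}$ of $\cT(\mu,\nu)$ for which
\begin{equation}\label{gap}
\delta^{58}\Lambda\le x<\delta^{-2}\Lambda.
\end{equation}

\begin{lemma}\label{l-win}
Let $b=(b_1,\dots,b_\ell)$ be uniform bits and $\cF_j=\sigma(b_1,\dots,b_j)$. Let
$V,U$ be random elements of $G,\wh G$, with laws $\mu,\nu$, and let $\mu_j$ be the
conditional law of $V$ given $\cF_j$. Put $d=\Phi(\mu)-\E\Phi(\mu_\ell)$ and
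$\eta=\eta_\Lambda(\mu,\nu)$. Then
\[
\sum_{j=1}^\ell\E|\wh\mu_j(U)-\wh\mu_{j-1}(U)|\lesssim\delta\bigl(\ell+d+\delta^{-59}\eta\ell\bigr).
\]
\end{lemma}

\begin{proof}
We may take $U$ and $V$ independent given $b$. Let $Z=Z(V)$ be a partition that
attains $\Phi(\mu)$, and let $\alpha^z$ attain $\Phi_1(\mu^z)$. Then
$H(Z)\le2N/\Lambda$ and $I_{\mu^z}(\alpha^z)\le N^{0.8}$. Let $\mu_j^z$ be the law of
$V$ given $\cF_j$ and $Z=z$.

Apply \eqref{refine} to $\mu_j$, and use the concavity of $\Phi$ and of
$I_\mu(\alpha)$. For $0\le j\le\ell$ this gives
\begin{equation}\label{drop}
d\ge\Lambda I(Z;b_1,\dots,b_j)+\E\varepsilon(\mu_j^Z,\alpha^Z)
+\E\bigl(\Phi_2(\mu^Z)-\Phi_2(\mu_j^Z)\bigr),
\end{equation}
and all three terms are nonnegative.

\emph{Step 1: reduction to a cell.} We have
$\wh\mu_j=\sum_zP(z\mid\cF_j)\wh{\mu_j^z}$. By \eqref{drop} and Pinsker's inequality,
$\E\sum_z|P(z\mid\cF_j)-P(z\mid b)|\le\sqrt{2d/\Lambda}$. Hence
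\[
\E|\wh\mu_j(U)-\wh\mu_{j-1}(U)|\le2\sqrt{2d/\Lambda}
+\E\bigl|\wh{\mu_j^Z}(U)-\wh{\mu_{j-1}^Z}(U)\bigr|.
\]
Let $\Gamma_z$ be the set of characters $u$ such that
\[
\varepsilon(\mu_j^z,\alpha^z)\le\delta^{49}\Lambda\quad\text{and}\quad|\wh{\mu_j^z}(u)|\ge\delta
\]
on at least one atom of at least one $\cF_j$, $0\le j\le\ell$. By \eqref{drop} and
Markov's inequality,
\[
\E\bigl(|\wh{\mu_j^Z}(U)|\,;\,U\notin\Gamma_Z\bigr)\le\delta+\frac d{\delta^{49}\Lambda}.
\]
Put $U'=U$ if
\[
U\in\Gamma_Z,\qquad P(b\mid Z)\le2P(b),\qquad\mu(Z)\ge e^{-\Lambda},
\]
and let $U'$ be the trivial character otherwise. The second condition fails with
probability at most $\sqrt{2d/\Lambda}$, and the third with probability at most
$2N/\Lambda^2$. Since $\ell\asymp\delta^{50}\Lambda$, we arrive at
\begin{equation}\label{reduce}
\E|\wh\mu_j(U)-\wh\mu_{j-1}(U)|\le C\delta\Bigl(1+\frac d\ell\Bigr)
+\E\bigl|\wh{\mu_j^Z}(U')-\wh{\mu_{j-1}^Z}(U')\bigr|.
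\end{equation}

\emph{Step 2: the entropy on a cell.} Let $\nu^z$ be the law of $U'$ given $Z=z$.
Away from the trivial character, $\nu^z\le2\nu\chi_{\Gamma_z}$. We estimate
$H(\cT(\mu^z,\nu^z))$. It vanishes if $\mu(z)<e^{-\Lambda}$, so assume that
$\mu(z)\ge e^{-\Lambda}$.

In $L^2(\mu)$ write each character as $u=u_1+u_2+u_3$, projecting onto the
eigenspaces of $\cT(\mu,\nu)$ with $x$ below, inside and above the range
\eqref{gap}. The kernel is counted in the third part. The first spectral subspace
has dimension at most $e^{\delta^{58}\Lambda}$. Let $E'\subset L^2(\mu^z)$ be spanned
by its restriction to $z$ and the constants.

Apply Lemma~\ref{l-spec}, with $\theta=\mu^z$ and $\alpha=\alpha^z$, on each of the
fewer than $2^{\ell+1}$ atoms that enter the definition of $\Gamma_z$. Adding the
resulting spaces to $E'$, we obtain a space $E''\supset E'$ with
\[
\dim E''\le e^{2\Lambda/\delta},\qquad\dist^2(u,E'')\le4N^{-0.15}\quad(u\in\Gamma_z).
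\]
Let $\Pi$ be the projection onto $E''$, and $\|\cdot\|_z$ the norm of $L^2(\mu^z)$.
For $u\in\Gamma_z$,
\[
\dist^2(u,E')\le\|u-u_1\|_z^2\le4N^{-0.15}+2\|u_2\|_z^2+2\|\Pi u_3\|_z^2.
\]
A unit vector $g\in L^2(\mu^z)$ satisfies
$\langle u_3,g\rangle_z=\langle u_3,g\chi_z/\mu(z)\rangle_{L^2(\mu)}$, and the last
vector has squared norm $1/\mu(z)\le e^\Lambda$. Summing over an orthonormal basis
of $E''$ gives
\[
\sum_u\nu(u)\|\Pi u_3\|_z^2\le e^{2\Lambda/\delta+\Lambda-\Lambda/\delta^2}\le N^{-1}.
\]
Also $\sum_z\mu(z)\sum_u\nu(u)\|u_2\|_z^2=\eta$. Thus the numbers
$p_z=\sum_u\nu^z(u)\dist^2(u,E')$ satisfy $\E p_Z\lesssim\eta+N^{-0.15}$.

Delete the off-diagonal blocks of $\cT(\mu^z,\nu^z)$ with respect to $E'$,
$E''\ominus E'$ and $(E'')^\perp$. This shows that
\[
H(\cT(\mu^z,\nu^z))\le\log3+\log\dim E'+p_z\,\frac{2\Lambda}{\delta}+4N^{-0.15}N.
\]
Consequently,
\begin{equation}\label{ent}
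\E H(\cT(\mu^Z,\nu^Z))\lesssim\delta^{58}\Lambda+\eta\Lambda/\delta.
\end{equation}

\emph{Step 3.} Apply Lemma~\ref{l-var} to $V$ and $U'$, conditionally on $Z=z$. By
\eqref{drop} and \eqref{ent}, the corresponding numbers $B_z$ satisfy
\[
\E B_Z\lesssim\delta^4\bigl(\ell+d+\delta^{-59}\eta\ell\bigr).
\]
Since $L\asymp\delta^{-2}$, the last term of \eqref{reduce}, averaged over $j$, is
$\lesssim\delta(1+d/\ell+\delta^{-59}\eta)^{1/2}$. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}
Let $U$ be an $\cF_N$-measurable character that attains the maximum in
\eqref{main}, and let $\nu_j$ be its conditional law given $\cF_j$. Consider
\[
\Lambda_s=N^{0.95}(\log N)^s,\qquad0\le s<\lceil\delta^{-59}\rceil.
\]
For large $N$ these numbers do not exceed $N^{0.99}$. The corresponding ranges
\eqref{gap} are disjoint, because $\delta^{-60}=\log N$. So
$\sum_s\eta_{\Lambda_s}(\mu_j,\nu_j)\le1$ for each $j$. We can therefore choose
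$\Lambda=\Lambda_s$, and then a residue $r$ modulo $\ell$, such that
\[
\sum_{0\le j<N,\ j\equiv r}\E\eta_\Lambda(\mu_j,\nu_j)\le\delta^{59}N/\ell.
\]
For each $j\equiv r$ with $0\le j\le N-\ell$, apply Lemma~\ref{l-win} conditionally
on $\cF_j$ to the next $\ell$ bits. The expectations of the numbers $d$ telescope,
and their sum is at most $2N$. So these windows contribute $O(\delta N)$. At most
$2\ell\le\delta N$ indices lie outside the windows, and each contributes at most
$2$. This proves \eqref{main}.\qed

\section{Growth of Fourier sums. Estimates from above}

Put $\Sigma_Nf=\max_{n\le2^N}|S_nf|$. Let $\cM f(x)$ be the supremum of the averages
of $|f|$ over all intervals of $\R$ containing $x$.

\begin{theorem}\label{t4}
For $f\in L^1(\T)$, an integer $N\ge2$, and $A,\tau>0$,
\[
\bigl|\{x\in\T\colon\cM f(x)\le A,\ \Sigma_Nf(x)>\tau A\varphi(N)\}\bigr|\lesssim e^{-c\tau}.
\]
\end{theorem}

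\begin{proof}
We may assume that $f\ge0$.

\emph{Step 1: exponential form of Theorem \ref{t3}.} In the setting of that theorem
put
\[
\mathcal V_{i,k}=\max_u\sum_{i<j\le k}|\wh\mu_j(u)-\wh\mu_{j-1}(u)|.
\]
Applying the theorem conditionally, with idle bits appended, we get
$\E(\mathcal V_{i,N}\mid\cF_i)\le B:=C\varphi(N)$. Put $k_0=0$, and let $k_{r+1}$ be the
first $k$ with $\mathcal V_{k_r,k}\ge2B$. Given $\cF_{k_r}$, such a $k$ exists with
probability at most $1/2$. Since $\mathcal V$ is subadditive and each term of the
sum is at most $2$, we have $P(\mathcal V_{0,N}>r(2B+2))\le2^{-r}$. Thus
\begin{equation}\label{jn}
\E\exp\bigl(c\,\mathcal V_{0,N}/\varphi(N)\bigr)\lesssim1.
\end{equation}

\emph{Step 2: a dyadic estimate.} Let $Q$ be an interval, and $Q_j(x)$ its dyadic
subinterval of generation $j$ containing $x$. Put
\begin{gather*}
m_j(x,n)=\frac1{|Q_j(x)|}\int_{Q_j(x)}f(y)e^{iny}\,dy,\\
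\mathcal V_Q(x)=\max_{1\le|n|\le2^N}\sum_{j=1}^N|m_j(x,n)-m_{j-1}(x,n)|.
\end{gather*}
We claim that
\begin{equation}\label{local}
\int_{Q\cap\{\cM f\le A\}}\exp\Bigl(\frac{c\,\mathcal V_Q(x)}{A\varphi(N)}\Bigr)dx\lesssim|Q|.
\end{equation}
We may assume that the average of $f$ over $Q$ is at most $A$. Take the maximal
dyadic subintervals of generation at most $N$ on which the average exceeds $A$,
together with the intervals of generation $N$ not contained in them. They form a
partition of $Q$ into intervals $R$ on which the average $f_R$ is at most $2A$.

Let $q=4^N$ and $G=\Z/q\Z$. Choose $x\in Q$ uniformly, and let the bits $b_j$
describe $Q_N(x)$. If $x\in R$, define $V$ as follows. With probability $f_R/(2A)$,
draw $y\in R$ with density proportional to $f$ and put
$V=\lfloor qy/2\pi\rfloor\bmod q$. Otherwise draw $V$ uniformly from $G$.

If $\cM f(x)\le A$, every $Q_j(x)$ is a union of intervals $R$. So for the
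characters $u_n(v)=e^{2\pi inv/q}$, $1\le|n|\le2^N$,
\[
\wh\mu_j(u_n)=\frac{m_j(x,n)}{2A}+O(2^{-N}).
\]
Now \eqref{local} follows from \eqref{jn}, with $2N$ in place of $N$.

\emph{Step 3: averaging over grids.} Choose $r\in[1,2]$ with density $1/(r\log2)$,
and then $a\in[0,r)$ uniformly. Let $Q(x)$ be the interval of the grid $a+r\Z$
containing $x$. Put $h=\chi_{[0,1/2)}-\chi_{[1/2,1)}$. If $Q_j(x)=[a',a'+s)$, then
\[
|m_{j+1}(x,n)-m_j(x,n)|=\Bigl|\frac1s\int f(y)e^{iny}h\Bigl(\frac{y-a'}s\Bigr)dy\Bigr|.
\]
Given $r$, the point $x$ is uniformly placed in $Q_j(x)$, and
\[
g(t):=\int_0^1h(t+t')\,dt'=-\sgn t\cdot\bigl(\min(|t|,1-|t|)\bigr)_+.
\]
Summing over $0\le j<N$ and averaging, we obtain, for $1\le|n|\le2^N$,
\[
\Bigl|\int f(x+t)e^{int}k(t)\,dt\Bigr|\le\E_{r,a}\mathcal V_{Q(x)}(x),
\]
where
\[
k(t)=\frac1{\log2}\int_{2^{1-N}}^2g\Bigl(\frac ts\Bigr)\frac{ds}{s^2}
=\frac1{t\log2}\int_{|t|/2}^{2^{N-1}|t|}g(v)\,dv.
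\]
The kernel $k$ vanishes for $|t|>2$ and is $O(2^N)$ for $|t|\le2^{1-N}$. Since
$\int_0^1g=-1/4$, we have $-4\log2\cdot k(t)=1/t+O(1)$ for $2^{1-N}\le|t|\le\pi$.
Finally,
\[
S_nf(x)=\frac1\pi\int_{-\pi}^\pi f(x+t)\frac{\sin nt}t\,dt+O(\|f\|_1),
\]
and $|\sin nt/t|\le2^N$ for $n\le2^N$. Therefore
\[
\Sigma_Nf(x)\lesssim\cM f(x)+\E_{r,a}\mathcal V_{Q(x)}(x).
\]
Jensen's inequality, \eqref{local} and Chebyshev's inequality complete the proof.
\end{proof}

\section{Growth of Fourier sums. Estimates from below}

Let $\Theta_M$ be the de la Vall\'ee Poussin mean. It keeps the frequencies
$|n|\le M$, removes those with $|n|\ge2M$, and has norm at most $3$ on $L^1(\T)$.

\begin{theorem}\label{t5}
For every large $N$ there is a trigonometric polynomial $f$ of degree at most
$2^{N+1}$ such that $\|f\|_1\lesssim1$ and $\Sigma_Nf\ge c\sqrt N$ on a set of
measure at least $1/16$.
\end{theorem}

\begin{proof}
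Let $\varkappa$ be a large absolute integer, and let $J$ be large. Consider the
dyadic intervals $I\subset[0,1)$ of length $2^{-J}$. Let $a_I$ be the left endpoint
of $I$, and $I_1,\dots,I_J$ its binary digits.

Divide $\{1,\dots,2\varkappa J^2\}$ into consecutive blocks
$\Omega_1,\dots,\Omega_{2J}$ of length $\varkappa J$. For each $1\le j\le J$ and each
binary word of length $j-1$, choose an element of $\Omega_{2j-1}$ and an element of
$\Omega_{2j}$, all uniformly and independently. Let $p(I,j)$ and $q(I,j)$ be the two
elements chosen for the word $I_1\dots I_{j-1}$. Put
\begin{align*}
n_I&=2^J\sum_{j=1}^J\bigl(I_j4^{p(I,j)}+4^{q(I,j)}\bigr),\\
y_I&=a_I+2^{-J}\sum_{j=1}^J\bigl(4^{-p(I,j)-1}+3I_j4^{-q(I,j)-1}\bigr).
\end{align*}
Then $0\le y_I-a_I\le2^{-J-2}$, and $n_I$ is a positive multiple of $2^{J+2}$.

Let $I\ne I'$ first differ in digit $i$, and expand $n_Iy_{I'}$ modulo $1$. The term
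$n_Ia_{I'}$ is an integer. For $j\le i$ we have $p(I,j)=p(I',j)$ and
$q(I,j)=q(I',j)$, and these matched exponents contribute
\[
\sum_{j\le i}\frac{I_j+3I'_j}4\equiv\frac14\sgn(a_I-a_{I'})\pmod1.
\]
Every other term involves two independent exponents, $s$ from $n_I$ and $s'$ from
$y_{I'}$. Such a term is an integer if $s>s'$, and lies in $[0,4^{s-s'}]$ otherwise.
There are $2J$ exponents $s$, and each block contains one exponent $s'$. Hence
\begin{equation}\label{phase}
n_Iy_{I'}\equiv\tfrac14\sgn(a_I-a_{I'})+\zeta_{II'}\pmod1,\qquad
\zeta_{II'}\ge0,\quad\E\zeta_{II'}\le3/\varkappa.
\end{equation}
So we can fix the choices in such a way that, for at least half of the intervals $I$,
\begin{equation}\label{err}
\sum_{I'\ne I}\frac{2^{-J}\zeta_{II'}}{|a_I-a_{I'}|}\lesssim\frac J\varkappa.
\end{equation}

Take such an $I$, put $\lambda=2\pi n_I$, and let $x$ lie in the third quarter of
$I$. For $I'\ne I$ the numbers $x-y_{I'}$ and $a_I-a_{I'}$ have the same sign and
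comparable size. By \eqref{phase},
\[
\sin\lambda(x-y_{I'})=-\sgn(x-y_{I'})\cos\lambda x+O(\zeta_{II'}).
\]
Let $\mu$ give mass $2^{-J}$ to each point $y_{I'}$. Using \eqref{err}, we get
\[
\Bigl|\int\frac{\sin\lambda(x-y)}{x-y}\,d\mu(y)\Bigr|\ge cJ|\cos\lambda x|-\frac{CJ}\varkappa-4.
\]
We have $|\cos\lambda x|\ge1/2$ on two thirds of this quarter. There the right-hand
side is $\gtrsim J$, provided that $\varkappa$ is large enough. The integral differs
from $\pi S_{\lfloor\lambda\rfloor}\mu(x)$ by $O(1)$, and $\lambda\le2^{CJ^2}$. It
remains to choose $J\asymp\sqrt N$ with $CJ^2\le N$ and to put $f=\Theta_{2^N}\mu$.
\end{proof}

\section{Applications and discussion}

\subsection{Proof of Theorem \ref{t1} (A)}
Fix $A$, and apply Theorem~\ref{t4} with $N=2^k$ and $\tau=2c^{-1}\log k$. By the
Borel--Cantelli lemma, for a.e.\ $x$ with $\cM f(x)\le A$ and all large $k$,
\[
\Sigma_{2^k}f(x)\lesssim A\,2^kk^{-1/60}\log k.
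\]
Since $\cM f<\infty$ a.e., this gives
\[
S_nf(x)=O\Bigl(\frac{\log n\,\log\log\log n}{(\log\log n)^{1/60}}\Bigr)\quad\text{a.e.}\tag*{\qed}
\]

\subsection{Proof of Theorem \ref{t2} (A)}
Put $M_k=2^{2^k}$ and $g_k=f-\Theta_{M_k}f$. By the Jackson--Stechkin theorem
\cite[Ch.~7]{DL}, $\|g_k\|_1\lesssim\omega_l(f,1/M_k)_1$. Since the modulus is
monotone, \eqref{dini} implies $\sum_k2^kk^{-\gamma}\|g_k\|_1<\infty$. By the
Hardy--Littlewood maximal theorem, the sets $\{\cM g_k>2^{-k}k^\gamma\}$ have
summable measures.

Apply Theorem~\ref{t4} to $g_k$ with $N=2^{k+1}+1$, $A=2^{-k}k^\gamma$ and
$\tau=2c^{-1}\log k$. For a.e.\ $x$ and all large $k$ we obtain
\[
\max_{n\le2M_{k+1}}|S_ng_k(x)|\lesssim k^{\gamma-1/60}\log k\to0.
\]
For $2M_k\le n\le2M_{k+1}$ we have $S_nf=\Theta_{M_k}f+S_ng_k$. Finally,
$\Theta_{M_k}f\to f$ a.e.\ by the Fej\'er--Lebesgue theorem.\qed

\subsection{Proof of Theorems \ref{t1} (B) and \ref{t2} (B)}
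Let $N_k$ be increasing large integers, and let $\epsilon_k>0$ satisfy
\[
\epsilon_{k+1}\le4^{-N_k},\qquad\epsilon_k\sqrt{N_k}\ge1.
\]
Let $f_k$ and $E_k$ be the polynomial and the set given by Theorem~\ref{t5} for
$N_k$. Choosing the shifts $x_k$ independently at random, we can arrange that a.e.\
$x$ lies in infinitely many of the sets $E_k+x_k$. Put
\[
f(x)=\sum_k\epsilon_kf_k(x-x_k).
\]
This series converges in $L^1(\T)$ and a.e.

If $x\in E_k+x_k$, there is $n\le2^{N_k}$ with $|S_nf_k(x-x_k)|\ge c\sqrt{N_k}$. The
bound $|S_ng|\lesssim(n+1)\|g\|_1$ shows two things. The terms of $f$ after the
$k$-th contribute $o(1)$ to $S_nf(x)$. Also $n>2^{N_{k-1}+1}$ for large $k$, so $S_n$
reproduces the terms before the $k$-th. Hence, for a.e.\ $x$ and infinitely many
$k$, there is $n$ with
\[
2^{N_{k-1}+1}<n\le2^{N_k},\qquad|S_nf(x)-f(x)|\ge c\,\epsilon_k\sqrt{N_k}-o(1).
\]

For Theorem~\ref{t1} (B) we may assume that $\psi\ge1$. Take
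$\epsilon_k=4^{-N_{k-1}}$, and then $N_k$ so large that
$\epsilon_k\sqrt{N_k}\ge k\psi(2^{N_k})$.

For Theorem~\ref{t2} (B) take $\epsilon_k=N_k^{-1/2}$ and $N_{k+1}=16^{N_k}$. Then
$S_nf(x)$ does not tend to $f(x)$ for a.e.\ $x$, so the Fourier series diverges a.e.\
by the Fej\'er--Lebesgue theorem. By Bernstein's inequality,
\[
\omega_1(f,t)_1\lesssim\sum_kN_k^{-1/2}\min(1,2^{N_k}t)\lesssim(\log(1/t))^{-1/2},
\qquad0<t<\tfrac12.\tag*{\qed}
\]

\subsection{Comparison with integrability conditions}
Theorem~\ref{t2} (A) applies to every function with
\[
\omega_1(f,t)_1=O\Bigl(\frac1{\log(1/t)\,\log\log(1/t)}\Bigr),
\]
for which the Dini integral may diverge. This class is not contained in $L\log L$:
it includes a function equal to
$\bigl(|x|\log^2(1/|x|)\log\log(1/|x|)\bigr)^{-1}$ near the origin and smooth
elsewhere. So the result is not a special case of Antonov's theorem on
$L\log L\log\log\log L$ \cite{An}, nor of a convergence theorem for $L\log L$.

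\subsection{What remains open}
Theorem~\ref{t1} does not determine the exact rate of growth, which lies between
$\sqrt{\log n}$ and $\log n/(\log\log n)^\gamma$. Nor do we settle the question,
attributed to Zygmund, whether $\omega_1(f,t)_1=O(1/\log(1/t))$ implies convergence
a.e. The proof of Theorem~\ref{t2} (A) would give a positive answer if
\eqref{main} held with $N(\log N)^{-a}$ for some $a>1$. Our argument cannot reach
this, because its gain comes from a choice among fewer than $\log N$ ranges
\eqref{gap}.

\end{document}
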